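\documentclass[twocolumn,nofootinbib,notitlepage]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\gb}{\bar g}
\newcommand{\p}{\partial}

\begin{document}

\title{A Null Singularity at the Threshold of Smooth Mass-less Scalar Field Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct $C^\infty$ spherically symmetric solutions of the Einstein equations with a mass-less scalar field in $3+1$ dimensions which start with a regular centre, contain no trapped surface, and end in a null singularity of zero mass. Each is the critical member of a continuous one-parameter family of smooth data. On one side of it the field disperses, and on the other it forms trapped surfaces of arbitrarily small mass. The solutions are obtained by letting a single dimensionless quantity, measured at the centre, drift slowly to its critical value. The drift is a free function, so these critical solutions need not echo and their rate of collapse is not universal.
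\end{abstract}

\maketitle

\section{Introduction}

The {\it Cosmic Censorship Conjecture} of Penrose \cite{Penrose} asks that the singularities of gravitational collapse be hidden from distant observers. Inhomogeneous dust violates it \cite{JD}, but dust can become singular even without gravity. A sharper test is the mass-less scalar field (MSF), whose singularities are due to gravity alone.

For the spherically symmetric MSF, Christodoulou proved that small data disperse \cite{C86} and that concentrated data form trapped surfaces \cite{C91}. He also found self-similar naked singularities \cite{C94}. These are unstable to rough perturbations \cite{C99}, although some of them are stable in their own H\"older class \cite{Zheng}. The self-similar families of Christodoulou and Brady \cite{C94,Brady} contain a further end-state, the {\it collapsed cone}. This is a singular outgoing null segment on which the area radius vanishes, with no trapped surface in its past. It is one of the boundary components allowed by Kommemi's classification \cite{Kommemi}. The self-similar examples are made by joining two pieces along the past light cone of the singularity, where in general they are only finitely differentiable. The exact solutions of Roberts \cite{Roberts} and Hayward \cite{Hayward} have null singularities too, but they do not evolve from smooth data with a regular centre.

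Choptuik \cite{Choptuik} found numerically that the threshold between dispersal and black-hole formation is governed by one discretely self-similar, or {\it echoing}, solution; see \cite{GHM} for a review. Reiterer and Trubowitz \cite{RT} proved the existence of such a solution in a neighbourhood of the causal past of its singular point. Cicortas and Kehle \cite{CK} constructed smooth echoing exteriors without an interior. Koushiki, Goswami and Joshi \cite{KGJ} approached the threshold covariantly. They expressed the slope of the apparent horizon through one dimensionless parameter $\eta$, and argued that dispersal and black-holes are separated by a {\it locally naked null singularity of zero mass}. Their classification rests on the possible limits of $\eta$, and they do not construct a solution which realises the critical case. The closest rigorous result is that of Cicortas and Rodnianski \cite{CR}. In $2+1$ dimensions with a negative cosmological constant, they place a collapsed cone on the threshold between non-collapse and trapped surface formation. Their data are $C^3$, are given on a bounded cone, and form families that are continuous in $C^2$.

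In the present work, we prove that the critical case proposed in \cite{KGJ} occurs in $3+1$ dimensions for $C^\infty$ data. We construct families of data, continuous with all derivatives on bounded sets, which pass from dispersal through a null singularity of zero mass to black-hole formation. The dispersing members are asymptotically flat and globally regular. To our knowledge, these are the first collapsed cones shown to form from smooth data in this model, and the first smooth solutions of it with known asymptotics that are proved to lie on the threshold.

The mechanism is as follows. In a self-similar solution, the field at the centre grows like $-k\log|u|$ as the proper time $u$ tends to zero. The non-smooth term at the past light cone has the exponent $k^2/(1-k^2)$ \cite{C94}. This exponent diverges as $k\to1$, but at $k=1$ the light cone has receded to infinity. We let $k$ depend on time and tend to $1$ so slowly that the light cone stays at a finite radius, while every finite obstruction to smoothness disappears. Two of our tools also appear in \cite{CR}: prescribing the field at the centre, and solving backwards in time so that the blue-shift acts as a damping. The argument for trapping is a version of Christodoulou's blue-shift instability \cite{C91,C99}.

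The paper is organised as follows. In Sec.~\ref{cov}, we introduce covariant variables and solve the field equations backwards from a prescribed central profile. In Sec.~\ref{main}, we construct the critical solution, determine the causal nature of its singularity, and perturb it to both sides of the threshold. The end-states are collected in the Theorem of Sec.~\ref{ends}. Sec.~\ref{disc} discusses the result and its limits.

We use the signature $(-,+,+,+)$ and normalise the field so that $R_{ab}=2\nabla_a\phi\nabla_b\phi$. The field of \cite{KGJ} is $\Psi=\sqrt2\,\phi$. Smooth means $C^\infty$, and $C$ denotes a constant which may change from line to line.

\section{Covariant Formalism in Spherical Symmetry}\label{cov}

\subsection{Null decomposition}

Let $r$ be the area radius and $m$ the Misner--Sharp mass, so that $1-2m/r=\nabla_ar\nabla^ar$. Let $L_+$ and $L_-$ be the future-directed outgoing and ingoing radial null vectors. Where $L_+r>0>L_-r$, we define
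\begin{gather}
D_\pm=\pm\frac{r}{L_\pm r}\,L_\pm,\qquad D_\pm\log r=\pm1,\nonumber\\
\theta=D_+\phi,\qquad \zeta=D_-\phi,\qquad \kappa=\frac{2m}{r-2m}.
\end{gather}
In the notation of \cite{KGJ}, $\theta=-\sqrt2\,\Psi_-/\tilde\Theta_{out}$ and $\zeta=\sqrt2\,\Psi_+/\tilde\Theta_{in}$. So $\theta$ and $\zeta$ are the strengths of the collapsing and dispersing modes, normalised to be independent of the scaling of $L_\pm$. The field equations \cite{C91,LOY} become
\begin{align}
D_+\kappa&=(1+\kappa)(\theta^2-\kappa), & D_+\zeta&=\theta-\kappa\zeta,\label{out}\\
D_-\kappa&=(1+\kappa)(\kappa-\zeta^2), & D_-\theta&=\kappa\theta-\zeta,\label{in}
\end{align}
together with
\begin{equation}
[D_-,D_+]=(\kappa-1)(D_++D_-).\label{comm}
\end{equation}
The Ricci scalar is
\begin{equation}
R^a{}_a=-\frac{2\theta\zeta}{(1+\kappa)r^2}.\label{ricci}
\end{equation}
The constant solution $\kappa=\theta=\zeta=1$ is Hayward's static space-time \cite{Hayward}, in which $2m/r=1/2$.

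\subsection{Evolution from the centre}

Let $u$ label the outgoing light cones by the proper time at their vertices. For a function $f$ on a cone, put $\bar f=r^{-1}\int_0^rf\,dr'$. Following \cite{C86}, we write $h=\p_r(r\phi)$, so that $\phi=\bar h$ and $\theta=h-\bar h$. The metric is
\begin{gather*}
ds^2=-g\gb\,du^2-2g\,du\,dr+r^2d\Omega^2,\\
g=\exp\int_0^r\theta^2\,\frac{dr'}{r'},\qquad 1+\kappa=g/\gb,
\end{gather*}
and the field equations are equivalent to
\begin{equation}
\p_uh-\tfrac12\gb\,\p_rh=\tfrac12\theta\,\p_r\gb.\label{bondi}
\end{equation}
Here $\gb\ge1$ and $\p_r\gb\ge0$. A {\it ray} will mean an ingoing radial null geodesic, $dr/du=-\gb/2$. With $q=\gb/2r$, we have
\begin{equation}
D_+=r\p_r,\quad D_-=q^{-1}\p_u-D_+,\quad D_+q=(\kappa-1)q.\label{q}
\end{equation}
Since $\kappa$ is finite, a solution of Eq.~(\ref{bondi}) has no trapped or marginally trapped sphere. The data on a cone are given by the function $\theta$. We call them {\it asymptotically flat} if $\theta=O(1/r)$, in which case $g$ and $m$ are bounded.

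Towards the past, rays emerge from the centre. The {\it central profile} $\phi_0(u)=h(u,0)$ is therefore free data for the backward evolution.

\begin{lemma}\label{back}
Let $u_1<u_2<u_3$, and let $\phi_0$ be smooth on $[u_1,u_3]$. Suppose that a smooth solution with central profile $\phi_0$ is given on $[u_2,u_3]\times[0,\infty)$.

(a) It has a unique smooth extension to $[u_1,u_3]\times[0,\infty)$ with central profile $\phi_0$. On $[u_1,u_2]\times[0,R]$, the values of $h$ lie between the extreme values of $\phi_0$ and $h(u_2,\cdot)|_{[0,R]}$. The $C^j$ norm of $h$ there is bounded in terms of $j$, $R$, $u_2-u_1$ and the $C^j$ norms of these two functions.

(b) Two smooth solutions on a rectangle with the same central profile agree inside any ray of the first which reaches the centre.
\end{lemma}

\begin{proof}
We work on $r\le R$. Towards the past, rays leave through $r=R$, so no condition is needed there. Let $M_j(u)=\max_{1\le i\le j}\sup_r|\p_r^ih|$. As in \cite{LOY}, we use the identities
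\begin{gather}
\p_r^j\bar f(r)=\int_0^1t^jf^{(j)}(tr)\,dt,\qquad \p_rg=g\,r(\p_r\bar h)^2,\nonumber\\
r\p_r^{j+1}\bar f=\p_r^jf-(j+1)\p_r^j\bar f.\label{avg}
\end{gather}
For $j\ge2$, they give $|\p_r^j\gb|\le C$ and $|\p_r^j(\theta\p_r\gb)|\le C(1+M_j)$, with $C$ depending on $M_{j-1}$ and $R$. Differentiating Eq.~(\ref{bondi}), we get
\begin{align}
(\p_u-\tfrac12\gb\p_r)\p_rh&=\p_r\gb\,\p_rh+\frac{\theta}{2r}(\p_rg-3\p_r\gb),\label{first}\\
|(\p_u-\tfrac12\gb\p_r)\p_r^jh|&\le C(1+M_j),\qquad j\ge2.\label{high}
\end{align}
At $r=0$, the differentiated equations determine $\p_r^jh$ inductively, as a polynomial in the first $j$ derivatives of $\phi_0$. For two functions with bounded $M_1$, the identity $\theta\p_r\gb=(g-\gb)\theta/r$ shows that their differences, written $\Delta$, obey
\begin{equation}
|\Delta\gb(r)|+|\Delta(\theta\p_r\gb)(r)|\le C\sup_{[0,r]}|\Delta h|.\label{lip}
\end{equation}
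Integrating the equation for $\Delta h$ along rays and using Gr\"onwall's inequality gives uniqueness and (b).

For local existence, take any smooth extension of the given solution which has the required derivatives at $r=0$. Iterate by evaluating $\gb$ and the right side of Eq.~(\ref{bondi}) on the previous iterate. All iterates are smooth and have the same derivatives at $r=0$. On an interval whose length depends only on $R$, $M_1(u_2)$ and $\sup|\phi_0'|$, they have bounded $M_1$, and they converge uniformly by Eq.~(\ref{lip}). The bounds leading to Eq.~(\ref{high}) are linear in $M_j$, so the iterates are bounded in every $C^j$ on the same interval. The limit is thus a smooth solution.

It remains to bound $M_1$. Fix a point $(u,r)$, and consider the region bounded by its outgoing cone, its future ray, the centre and, if the ray reaches it, the cone $u_2$. Along rays in this region, $dh/d(-u)=\frac12\p_r\gb\,(\bar h-h)$. Here $\p_r\gb\ge0$, and $\bar h$ is an average of values of $h$ in the region. If $h_+$ is the largest value of the data on the region, Gr\"onwall's inequality applied to $\sup(h-h_+)_+$ gives $h\le h_+$. The lower bound is proved in the same way.

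Since $\gb\ge1$, the region lasts for a time at most $2r$. Hence $|h(u,r)-\phi_0(u)|\le Cr$, with $C$ depending only on the $C^1$ norms of the data. So $\theta/r$, $g$, $\p_rg$ and $\p_r\gb$ are bounded, and Eq.~(\ref{first}) bounds $M_1$. The solution therefore continues to $u_1$. Eq.~(\ref{high}) bounds $M_j$, and Eq.~(\ref{bondi}) bounds the $u$-derivatives.
\end{proof}

Such a solution is a smooth space-time at $r=0$ as well. To see this, let $\underline u$ be the advanced time which equals $u$ at the centre, and put $t=(\underline u+u)/2$ and $\varrho=(\underline u-u)/2$. The metric takes the form $e^{2f}(-dt^2+d\varrho^2)+r^2d\Omega^2$. The field equations are invariant under $(\varrho,r)\to(-\varrho,-r)$, and we have just seen that $\phi_0$ fixes the Taylor series at the centre. So $f$ and $\phi$ are even in $\varrho$ to all orders, and $r$ is odd. Since $\p_\varrho r=e^f=1$ at the centre, the metric and the field are smooth in Cartesian co-ordinates.

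\section{Mass-less Scalar Field with a Critical Central Profile}\label{main}

For $-1\le u<0$, we use the scale-invariant variables
\[
s=-\log|u|,\quad x=\frac r{|u|},\quad \xi=\log x,\quad \beta=\frac{2x}{\gb}.
\]
Eq.~(\ref{q}) becomes
\begin{equation}
D_+=\p_\xi,\quad D_-=\beta\p_s+(\beta-1)\p_\xi,\quad \p_\xi\beta=(1-\kappa)\beta,\label{beta}
\end{equation}
and rays obey $d\xi/ds=1-1/\beta$. We describe the central profile by the dimensionless quantity
\[
k(s)=|u|\,\phi_0'(u)=1-\epsilon(s),\qquad I(s)=\int_0^s\epsilon\,ds',
\]
so that $\phi_0=s-I(s)$.

\begin{definition}
A smooth function $\epsilon$ on $[0,\infty)$ is {\it admissible} if it and all its derivatives are bounded, $\epsilon\to0$ as $s\to\infty$, and
\begin{equation}
\int_0^\infty e^{-I(s)/4}\,ds<\infty.\label{adm}
\end{equation}
\end{definition}

Examples are $\epsilon=(1+s)^{-\gamma}$ with $0<\gamma<1$, and $\epsilon=\gamma/(1+s)$ with $\gamma>4$. Since $\epsilon$ is bounded, Eq.~(\ref{adm}) forces $I\to\infty$. We fix an admissible $\epsilon$ from now on.

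\subsection{The homothetic core}

We begin with the self-similar solution for $k=1$, which belongs to the class studied in \cite{Brady}.

\begin{lemma}\label{core}
Eq.~(\ref{bondi}) has a smooth solution $h=s+H(x)$ on $0\le x<\infty$, with $H(0)=0$. It has $\beta<1$ everywhere, and $\theta,\zeta,\kappa,\beta\to1$ as $x\to\infty$. All its rays reach the centre at finite $s$.
\end{lemma}

\begin{proof}
The equation for $H$ is $H'=(2-\theta\gb')/(\gb-2x)$. On the ball $\sup|H|/x\le3$, both $\gb-1$ and $\theta\gb'$ are $O(x^2)$, with Lipschitz constants $O(x^2)$. So the integrated equation is a contraction on a short interval. By Eq.~(\ref{avg}), if $H$ is $C^j$ then so are $\gb$ and $\theta\gb'$. Hence $H$ is smooth, and $\theta=x+O(x^2)$.

The solution continues as that of a regular system of ordinary differential equations while $y=1-\beta$ is positive and $\theta$ is bounded. Since $\phi=s+\bar H$, we have $\zeta=\beta-y\theta$. On functions of $x$ we have $D_-=-yD_+$. Eqs.~(\ref{out}), (\ref{in}) and (\ref{beta}) then give
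\begin{gather*}
\kappa=1-y(1+\theta)^2,\qquad \p_\xi\log\frac y{1-y}=-(1+\theta)^2,\\
y\,\p_\xi\theta=\beta-(\kappa+y)\theta.
\end{gather*}
The last equation keeps $\theta$ positive, and so $0\le\kappa<1$. By $\p_\xi\log(1+\kappa)=\theta^2-\kappa$, the function $\theta^2$ is integrable on bounded $\xi$-intervals. Hence $y$ is bounded below on such intervals, and $\theta\le y^{-1/2}$ is bounded there. The solution is therefore global, with $y>0$.

The second equation shows that $y\to0$. As $\kappa<1$, the third gives $\liminf\theta\ge1$. Eq.~(\ref{out}) then gives $\liminf\kappa\ge1$, so $\kappa\to1$. Returning to the third equation, we find $\theta\to1$, and so $\zeta\to1$. Finally, rays obey $dx/ds=-\gb y/2$, which is negative and bounded away from zero for bounded $x$.
\end{proof}

Let $\chi$ be a smooth cut-off which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For real $p\ge1$, we put
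\[
k_p(s)=1-\epsilon(s)\chi(s-p).
\]
Let $h_p$ be the solution with this profile and with $\phi_0(-1)=0$, which equals $s+H(x)$ plus a constant for $s\ge p+1$. By Lemma~\ref{back}, it exists for all $s\ge0$ and $r\ge0$. The critical solution will be the limit of $h_p$ as $p\to\infty$.

\begin{lemma}\label{local}
For each $X$ and $j$, $h_p(s,\cdot)-h_p(s,0)$ tends to $H$ in $C^j(0\le x\le X)$ as $s\to\infty$, uniformly in $p$.
\end{lemma}

\begin{proof}
Take any sequences $p_i$ and $s_i\to\infty$. Rescale $u$ and $r$ so that $s_i$ moves to $0$, and subtract a constant so that $h$ vanishes at the vertex of that cone. The rescaled functions $k_{p_i}$ tend to $1$, with bounded derivatives. Choose $T$ larger than the time at which the ray of $s+H$ from $(s,x)=(0,X+1)$ reaches the centre.

Multiply the rescaled $k_{p_i}$ by $\chi(s-T)$. Let $\hat h_i$ be the solutions with these profiles which are flat for $s\ge T+1$. By Lemma~\ref{back}(a), a subsequence converges with all derivatives on compact sets. The limit has $k=1$ on $[0,T]$, so by Lemma~\ref{back}(b) it equals $s+H$ inside the ray from $(0,X+1)$. For large $i$, the ray of $\hat h_i$ from $(0,X)$ therefore reaches the centre before $T$. By Lemma~\ref{back}(b) again, $\hat h_i$ equals the rescaled $h_{p_i}$ inside this ray. So every sequence has a subsequence along which the claimed convergence holds.
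\end{proof}

\subsection{The far region}

Outside the core, we compare $h_p$ with Hayward's solution. Put
\[
a=\theta-1,\qquad \omega=\zeta-\kappa,\qquad c=(1+\kappa)\theta+\kappa.
\]
Eqs.~(\ref{out}) and (\ref{in}) give, with no approximation,
\begin{equation}
D_-a=\kappa a-\omega,\qquad D_+\omega=-\kappa\omega-ca.\label{aw}
\end{equation}
Near Hayward's solution $c$ is close to $3$. With $Q=3(1-1/\beta)a^2-\omega^2/\beta$, Eqs.~(\ref{beta}) and (\ref{aw}) yield
\begin{multline}
\p_s(3a^2)+\p_\xi Q\\
=\frac{(1+\kappa)(3a^2+\omega^2)+2(c-3)a\omega}{\beta}.\label{energy}
\end{multline}
The right side is positive there, which gives stability towards the past.

\begin{lemma}\label{far}
Let $\delta_0>0$ be a sufficiently small absolute constant. There are $s_0>0$, $\xi_0$ and $C$ such that, for all $p$, $s\ge s_0$ and $\xi\ge\xi_0$, the quantities $\theta,\zeta,\kappa,\beta$ of $h_p$ are within $\delta_0$ of $1$, and
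\begin{equation}
|\theta-1|+|\zeta-1|+|\kappa-1|\le Ce^{-\xi/2}.\label{decay}
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\delta\ll\delta_0$. Choose $\xi_0$ so that the four quantities of Lemma~\ref{core} are within $\delta$ of $1$ for $\xi\ge\xi_0$. By Lemma~\ref{local}, choose $s_0$ so that those of $h_p$ are within $2\delta$ of $1$ on $\xi=\xi_0$ for $s\ge s_0$.

Fix a large $R$, and work on $\xi_0\le\xi\le s+\log R$. The bound by $\delta_0$ holds for $s\ge p+1$. We assume it for $s\ge s'$, where $s'\ge s_0$, and improve it. The constants in this step are absolute. Put $\rho=e^{\xi-\xi_0}$ and $E(s)=\int3\rho a^2d\xi$. By Eq.~(\ref{energy}),
\begin{align*}
\p_s(3\rho a^2)+\p_\xi(\rho Q)&=\rho\,[6a^2+\omega^2+O(\delta_0)(a^2+\omega^2)]\\
&\ge\tfrac92\rho a^2.
\end{align*}
The moving outer boundary contributes $\rho(3a^2-Q)=\rho(3a^2+\omega^2)/\beta\ge0$ to $dE/ds$. The inner boundary contributes $Q\ge-C\delta^2$. Thus
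\[
\frac{dE}{ds}\ge\tfrac32E-C\delta^2.
\]
Since $a$ is bounded, $E=O(e^s)$ as $s\to\infty$. Integrating from infinity gives $E\le C\delta^2$.

Along an outgoing cone, $\omega$ obeys Eq.~(\ref{aw}), and
\[
\p_\xi(\kappa-1)=(1+\kappa)[(\theta+1)a-(\kappa-1)].
\]
Both equations have a damping rate larger than $3/4$. The Cauchy--Schwarz inequality and the bound on $E$ give $|\omega|+|\kappa-1|\le C\delta\rho^{-1/2}$. Eq.~(\ref{beta}) then gives $|\beta-1|\le C\delta$. Next,
\[
D_-(\rho^{1/2}a)=\Big(\kappa+\frac{\beta-1}2\Big)\rho^{1/2}a-\rho^{1/2}\omega,
\]
and the bracket exceeds $1/2$. Followed to the future, each ray stays in $r\le R$ and reaches $\xi=\xi_0$, by Lemma~\ref{core}. Integrating back from that point gives $|a|\le C\delta\rho^{-1/2}$.

For small $\delta$, these bounds improve the assumption. By continuity they hold for all $s\ge s_0$, and they do not depend on $R$ or $p$.
\end{proof}

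The next lemma is the source of smoothness across the past light cone of the singularity.

\begin{lemma}\label{smooth}
For each $j$ there is $s_j$ such that $\theta_j=\p_\xi^j\theta$ is bounded on $\{s\ge s_j,\ \xi\ge\xi_0\}$, uniformly in $p$.
\end{lemma}

\begin{proof}
Induction with Eqs.~(\ref{out})--(\ref{comm}) gives
\begin{equation}
D_-\theta_j=[\kappa+j(\kappa-1)]\,\theta_j+P_j,\label{comj}
\end{equation}
where $P_j$ is a polynomial in $\kappa,\zeta,\theta,\dots,\theta_{j-1}$. By Eq.~(\ref{decay}), the square bracket is at least $1/2$ for $\xi\ge\xi_j$, if $\xi_j$ is large enough. By Lemma~\ref{local}, there is $s_j\ge s_{j-1}$ such that $\theta_j$ is uniformly bounded for $s\ge s_j$ and $\xi_0\le\xi\le\xi_j$. From a point with $\xi>\xi_j$, follow the ray to the future until it meets $\xi=\xi_j$. Integrating Eq.~(\ref{comj}) backwards bounds $|\theta_j|$ by its value there plus $2\sup|P_j|$. This is bounded by the induction hypothesis.
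\end{proof}

By Lemmas~\ref{local} and \ref{smooth}, $h_p$ is bounded in $C^j$ on bounded parts of every cone $s\ge s_j$, uniformly in $p$. Lemma~\ref{back}(a) carries these bounds back to $s_0$. So each sequence $p_i\to\infty$ has a subsequence along which $h_{p_i}$ converges, with all derivatives, on compact subsets of $\{s\ge s_0,\ r\ge0\}$. Any such limit $h$ is a smooth solution with profile $k=1-\epsilon$, and it satisfies the estimates of Lemmas~\ref{local}--\ref{smooth}.

\subsection{Collapsing field and causal nature of the singularity}\label{causal}

Let $h$ be one of these limits, and take $u_0=-e^{-s_0}$ as the initial cone. Since $\beta\ge1/2$ in the far region, every ray meets this cone in the past. We label a ray by its radius $v$ there, so that $(u,v)$ are double null co-ordinates.

\begin{lemma}\label{rays}
There is $v_*\in(0,\infty)$ such that the ray $v$ reaches the centre at some $u<0$ exactly when $v<v_*$. Along every ray with $v\ge v_*$, we have $\xi\to\infty$ and $r\to0$ as $u\to0$. For each sufficiently large $v$,
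\begin{equation}
\log r=\log|u|+\tfrac12I(s)+O(1).\label{rate}
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\ge\xi_0$, Eq.~(\ref{decay}) gives $\phi=\phi_0+\int_{-\infty}^\xi\theta\,d\xi'=\phi_0+\xi+O(1)$, uniformly in $s$. Since $\log r=\xi-s$, we obtain
\[
\phi+\log r=2\xi-I(s)+O(1).
\]
On the other hand, $D_-(\phi+\log r)=\zeta-1=O(e^{-\xi/2})$. So a ray starting at $\xi(s_0)=\Xi$ obeys
\begin{multline*}
\Big|\xi(s)-\Xi-\tfrac12\big(I(s)-I(s_0)\big)\Big|\\
\le C_1+C_1\int_{s_0}^se^{-\xi/2}ds'
\end{multline*}
while it stays in the far region, with $C_1$ independent of $\Xi$. As long as the left side is at most $3C_1$, the integral is at most $Ce^{-\Xi/2}$, by Eq.~(\ref{adm}). For large $\Xi$ this is less than $1$. Also $\xi>\xi_0$, because $I$ is bounded below. By continuity, the left side never exceeds $2C_1$. Such a ray never reaches the centre, and it satisfies Eq.~(\ref{rate}).

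Rays with small $v$ do reach the centre. Rays do not cross one another, and they meet the centre transversally. So those which reach it form an interval $[0,v_*)$, with $0<v_*<\infty$.

Fix $X$. By Lemmas~\ref{core} and \ref{local}, $dx/ds=\frac12\gb(\beta-1)$ is negative and bounded away from zero on $x\le X$ for large $s$. A ray which is in $x\le X$ at a late time therefore reaches the centre. So $\xi\to\infty$ along the rays $v\ge v_*$. In the far region $d\log r/ds=-1/\beta\le-1/2$, and so $r\to0$.
\end{proof}

In the $(u,v)$ plane, the centre ends at $(0,v_*)$. The future boundary of the space-time is the outgoing null line
\[
\mathcal B=\{u=0,\ v\ge v_*\}.
\]
By Lemma~\ref{rays} and Eqs.~(\ref{decay}) and (\ref{ricci}), along every ray ending on $\mathcal B$,
\begin{equation}
r\to0,\quad \frac{2m}r\to\frac12,\quad \theta,\zeta\to1,\quad r^2R^a{}_a\to-1.\label{limits}
\end{equation}
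So $\mathcal B$ is a null curvature singularity on which the mass vanishes.

\begin{lemma}\label{unique}
The limit $h$ does not depend on the subsequence. Hence $h_p\to h$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Let $\tilde h$ be a second limit, and let $\Delta$ denote differences at equal $(s,\xi)$. Let $\xi_*(s)$ be the position of the ray $v_*$ of $h$. By Lemma~\ref{back}(b) and continuity, the two solutions agree for $\xi\le\xi_*$. We take $s$ large, so that $\xi_*$ is large, and write $\|\cdot\|$ for the norm of $L^2(\xi_*,\infty)$.

Interpolating between Eq.~(\ref{decay}) and Lemma~\ref{smooth} with $j=2$ gives $\p_\xi\tilde a=O(e^{-\xi/4})$. So $\Delta a$ and $\Delta\omega$ obey Eq.~(\ref{aw}), with the coefficients of $h$, up to errors bounded by
\[
Ce^{-\xi/4}\big(|\Delta a|+|\Delta\kappa|+|\Delta\beta|\big).
\]
The equation for $\Delta\kappa$ along a cone is damped, has a source $O(|\Delta a|)$, and has zero initial value at $\xi_*$. Hence $\|\Delta\kappa\|\le C\|\Delta a\|$. Eq.~(\ref{beta}) then gives $|\Delta\beta|\le C(\xi-\xi_*)^{1/2}\|\Delta a\|$. The errors therefore have norm at most $Ce^{-\xi_*/4}\|\Delta a\|$.

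Now integrate the analogue of Eq.~(\ref{energy}) for the differences. The boundary terms vanish at $\xi_*$ and at infinity. For large $s$, we get $d\|\Delta a\|^2/ds\ge\|\Delta a\|^2$. Since $\|\Delta a\|$ is bounded, it vanishes for large $s$. Lemma~\ref{back}(a) then gives $h=\tilde h$ everywhere.
\end{proof}

\subsection{The dispersing side}\label{disp}

We now switch the central profile off at a late time. Let $p\ge s_0$. At $s=p+1$, the ray of $h_p$ from $(u_0,r=p)$ has $x\le pe^{p+1}$, if it has not already reached the centre. By Lemma~\ref{core}, it reaches the centre before a time $T(p)>p+1$, which we may take to be continuous in $p$.

Let $h^\circ_p$ be the solution with profile $k_p(s)\chi(s-T(p))$ which is flat from $u_f=-e^{-T(p)-1}$ onwards. By Lemma~\ref{back}, it is smooth for all $u\ge u_0$ and $r\ge0$, and it equals $h_p$ on the initial cone for $r\le p$. The bounds and the uniqueness in that lemma also show that it depends continuously on $p$, with all derivatives, on compact sets.

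\begin{lemma}\label{flat}
The data of $h^\circ_p$ are asymptotically flat, and $h^\circ_p$ is their future development.
\end{lemma}

\begin{proof}
Put $F=\log(1+\kappa)$ and $W=\theta^2+\kappa-2F+2\log2$, and note that $W>0$. We have $D_+F=\theta^2-\kappa$ and $D_-F=\kappa-\zeta^2$. By Eqs.~(\ref{out}), (\ref{in}) and (\ref{q}),
\begin{align}
&\frac rq\Big[\p_u\Big(\frac{\theta^2-F}r\Big)-\p_r(qW)\Big]\nonumber\\
&\quad=(D_-+D_+)(\theta^2-F)-D_+W-(\kappa-1)W\nonumber\\
&\quad=(\theta-\zeta)^2+2(\kappa-1)(F-\log2)\ \ge\ 0.\label{mono}
\end{align}
Integrate over $[u,u_f]\times[1,R]$. On $u=u_f$ we have $\theta=F=0$, and the flux through $r=R$ has a favourable sign. So $\int_1^R(\theta^2-F)\,dr/r\le C$, for all $u_0\le u\le u_f$ and all $R$. Using $\theta^2=\kappa+D_+F$, this becomes
\[
F(u,R)+\int_1^R(\kappa-F)\frac{dr}r\le C.
\]
Hence $\kappa$ is bounded, and so is $\int_1^\infty\kappa^2dr/r$. Since $D_+\log\gb=\kappa$, the Cauchy--Schwarz inequality gives $\gb\le C(1+r)^{1/4}$.

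Subtract a constant so that $h^\circ_p=0$ at $u_f$. By Lemma~\ref{back}(a), $\theta$ is bounded. Along a ray at large $r$, the value of $\log r$ changes by $O(r^{-3/4})$ before $u_f$, and $D_-h^\circ_p=\kappa\theta$. So $h^\circ_p$, and with it $\theta$, is $O(r^{-3/4})$. Then $g$ is bounded. So is $m$, because $\p_r(2m)=\theta^2/(1+\kappa)$.

It follows that $\kappa$ and the change in $\log r$ are both $O(1/r)$. Repeating the argument gives $h^\circ_p=O(r^{-11/4})$, and so $\theta=O(1/r)$. As $\gb$ is bounded, every ray meets the initial cone in the past.
\end{proof}

\subsection{The black-hole side}\label{trap}

Fix a ray $v_1\ge v_*$ of $h$, and put $z=\log(v/v_1)$. Let $b\ge0$ be a smooth function supported in $(0,1)$, with $\max b=1$. For small $\lambda>0$, we replace the initial value of $\theta$ by
\begin{equation}
\tilde\theta=\theta+A\,b(z/\lambda),\qquad A=\lambda^{N}.\label{bump}
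\end{equation}
The solution is unchanged for $v\le v_1$.

\begin{lemma}\label{trapped}
There is a continuous function $N(\lambda)$, with $N\to\infty$ as $\lambda\to0$, such that for small $\lambda$ trapped spheres form in the strip $0\le z\le\lambda$. The first marginally trapped sphere in the strip has mass $\lambda^{N+O(1)}$.
\end{lemma}

\begin{proof}
We use the extension principle away from the centre \cite{C91,Dafermos,Kommemi}. It states that a smooth solution extends to the future vertex of any characteristic rectangle which has no trapped spheres and on which $r$ is bounded away from zero. So the perturbed solution exists in the strip, for $u<0$, at least until a marginally trapped sphere appears.

Let $r_1$ and $\kappa_1$ be the values on the ray $v_1$, and label the outgoing cones by $\sigma=\log(v_1/r_1)$. With $\ell=\p_z\log r$ and $n=-\p_\sigma\log r$, the equations are
\begin{gather}
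\p_\sigma\theta=n(\kappa\theta-\zeta),\qquad \p_\sigma\log\ell=n(1-\kappa),\label{sig}\\
\p_z\kappa=\ell(1+\kappa)(\theta^2-\kappa),\qquad \p_z\zeta=\ell(\theta-\kappa\zeta),\nonumber\\
\p_z\log n=\ell(\kappa-1),\label{zed}
\end{gather}
with $\ell=1$ at $\sigma=0$ and $n=1$ at $z=0$. Put
\[
G(\sigma)=\exp\int_0^\sigma\kappa_1\,d\sigma',\qquad \Lambda(\sigma)=\sigma-\log G.
\]
Since $\kappa_1\to1$, we have $\Lambda=o(\sigma)$. Fix $K$ with $\frac12\int_0^1(1+Kb)^2>6$, and define $\sigma_1$ by $AG(\sigma_1)=K$. For fixed $N$, we have $\sigma_1\sim N\log(1/\lambda)$. So we can let $N(\lambda)\to\infty$ continuously, and slowly enough that
\[
\lambda^{3/4}\sigma_1\to0,\qquad \sup_{[0,\sigma_1]}|\Lambda|\le\tfrac14\log(1/\lambda).
\]

{\it Growth of the perturbation.} On an interval $[0,\sigma']$ with $\sigma'\le\sigma_1$, assume that $|\tilde\theta-\theta|\le2K$, and that $|\log\ell-\Lambda|\le1$ for both solutions. Then $\int\ell\,dz\le C\lambda^{3/4}$. By Eq.~(\ref{zed}), the quantities $\kappa,\zeta,n$ of both solutions differ from their values at $z=0$ by $O(\lambda^{3/4})$. Eq.~(\ref{sig}) then gives $\log\ell=\Lambda+O(\lambda^{3/4}\sigma_1)$ for both.

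Let $d(\sigma)=\sup_z(|\tilde\theta-\theta|+|\log(\tilde\ell/\ell)|)$. By Eq.~(\ref{zed}), the two solutions differ in $\kappa,\zeta,n$ by at most $C\lambda^{3/4}d$. Hence
\[
|(\p_\sigma-\kappa_1)(\tilde\theta-\theta)|+|\p_\sigma\log(\tilde\ell/\ell)|\le C\lambda^{3/4}d.
\]
As $G$ is non-decreasing, Gr\"onwall's inequality for $d/G$ gives
\[
\tilde\theta-\theta=AG(\sigma)\big[b(z/\lambda)+O(\lambda^{3/4}\sigma_1)\big].
\]
This improves the assumptions, so they hold up to $\sigma_1$.

We now drop the tildes, and write $[f]$ for the increase of $f$ across the strip. At $\sigma_1$, we have $\theta=1+Kb+o(1)$ and $\kappa=1+o(1)$, and $r\ell$ is constant across the strip up to a factor $1+o(1)$. Since $\p_z(2m)=r\ell\theta^2/(1+\kappa)$, it follows that $[2m]>6w$, where $w$ is the value of $[r]$ at $\sigma_1$. Both $w$ and $r_1(\sigma_1)$ are $\lambda^{N+O(1)}$, and $w<r_1(\sigma_1)$.

{\it Trapping.} While no sphere is marginally trapped, Eqs.~(\ref{in}) and (\ref{sig}) give
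\begin{align*}
D_-\p_zr&=-\kappa\,r\ell,\\
D_-\p_z(2m)&=\frac{(1-\theta\zeta)^2-1}{1+\kappa}\,r\ell\ \ge\ -r\ell.
\end{align*}
So $[r]$ does not increase, and $[2m]-4[r]$ does not decrease as long as $\kappa\ge1/4$ in the strip. For $\sigma\ge\sigma_1$ and $r_1\ge w$, we have $r\le2r_1$. Also, $m$ increases outwards, and $2m/r\ge2/5$ on the ray $v_1$. Therefore $2m/r\ge1/5$ in the strip, which means $\kappa\ge1/4$.

If this continued until $r_1=w$, then on the outer ray we would have
\[
2m\ge[2m]>2w+4[r]>r_1+[r]=r,
\]
which is a contradiction. So a marginally trapped sphere forms first, with radius between $w$ and $2r_1(\sigma_1)$. The field equations make $r\p_zr$ strictly decreasing along rays, so trapped spheres lie immediately to its future.
\end{proof}

\subsection{The end-states}\label{ends}

We can now define the family of data $\theta_\lambda$ on the cone $u=u_0$. For $\lambda=0$, take the data of $h$. For $\lambda<0$, take the data of $h^\circ_p$ with $p=1/|\lambda|$. For $\lambda>0$, take Eq.~(\ref{bump}) with $v_1=v_*$, and multiply it by $\chi(r-1/\lambda)$. For small $\lambda$, this cut-off does not affect the strip of Lemma~\ref{trapped}.

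The family is continuous at $\lambda=0$ from below by Lemma~\ref{unique}. It is continuous from above because $\lambda^{N(\lambda)-j}\to0$ for every $j$. Together with Secs.~\ref{causal}--\ref{trap}, this proves our main result.

\begin{theorem}
For every admissible $\epsilon$, there is a family $\theta_\lambda$, $|\lambda|\le\lambda_0$, of smooth data on an outgoing light cone with a regular vertex. The data contain no trapped sphere, depend continuously on $\lambda$ in $C^\infty([0,R])$ for every $R$, and are asymptotically flat for $\lambda\ne0$. Their developments have the following end-states.
\begin{enumerate}
\item {\bf Dispersal} ($\lambda<0$). The space-time has no singularity and no trapped sphere. It is exactly Minkowskian after a finite retarded time.

\item {\bf Black-hole} ($\lambda>0$). Trapped spheres form between the rays $v_*$ and $v_*e^\lambda$. The mass $m_\lambda$ of the first marginally trapped sphere there tends to zero, with $\log m_\lambda/\log A\to1$ as $\lambda\to0$. Here $A$ is the amplitude of the perturbation in Eq.~(\ref{bump}).

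\item {\bf Null singularity} ($\lambda=0$). The space-time is smooth for $u<0$ and has no trapped or marginally trapped sphere. At the centre, $R^a{}_a=-2(1-\epsilon)^2/u^2$. The future boundary is the outgoing null line $\mathcal B$, which starts at the end of the centre. On it $r$ and $m$ vanish and the curvature diverges, with the limits in Eq.~(\ref{limits}). On the past light cone of its first point, $r/|u|\to\infty$. Along all sufficiently distant rays, $r$ is comparable to $|u|\,e^{I(s)/2}$.
\end{enumerate}
\end{theorem}

The critical data are not asymptotically flat, since $2m/r\to1/2$ at infinity. However, we may apply Lemma~\ref{trapped} on any ray $v_1>v_*$ and cut the data off beyond the strip. This leaves the region $v\le v_1$ unchanged, and gives the following.

\begin{corollary}
For every $v_1>v_*$, there are smooth asymptotically flat data without trapped spheres which form a black-hole whose singular boundary contains the null segment $\{u=0,\ v_*\le v\le v_1\}$. No trapped or marginally trapped sphere lies in the past of this segment.
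\end{corollary}

\section{Discussion}\label{disc}

We have shown that a null singularity of zero mass forms from smooth data in MSF collapse, and that it separates dispersal from black-hole formation. This establishes the existence of the critical case proposed in \cite{KGJ}. Our solutions also refine that picture in three ways.

\textbf{a)} The critical space-time has no apparent horizon, so the slope of the horizon cannot describe it. Its end-state is fixed by the way in which $k=|u|\phi_0'$ approaches $1$. If $k=1$ at late times, as for $h_p$, every ray reaches a regular centre. If the approach is admissible, all rays beyond a finite radius end on a null singularity.

\textbf{b)} No single self-similar solution describes the whole past of the singular point. On the scale $|u|$, the solution tends to the homothetic core of Lemma~\ref{core}. The past light cone lies at a radius much larger than $|u|$, and there the solution tends to Hayward's space-time. The central value of $u^2R^a{}_a$ converges, so there is no echoing.

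\textbf{c)} Universality does not hold for all smooth families. The limits in Eq.~(\ref{limits}) are common to our solutions, but the rate in Eq.~(\ref{rate}) contains a free function. For example, $\epsilon=\gamma/(1+s)$ makes $r$ comparable to $|u|\,|\log|u||^{\gamma/2}$, for any $\gamma>4$. The exponent $1$ in the Theorem agrees with the linear analysis of \cite{Hayward}. It refers to a marginally trapped sphere along our particular family, and not to the final mass of the black-hole.

The result has limits. The singularity is locally naked in the sense of \cite{CR}: it has a null part, and no trapped surface precedes it. It has no regular Cauchy horizon, so it is not a counter-example to weak cosmic censorship. Our families are continuous on bounded parts of the initial cone, and we do not claim continuity in a norm weighted at infinity. Finally, these families are specially constructed, and the result does not conflict with Choptuik's observations for generic ones. We expect that our critical solutions have infinite co-dimension, but we have not proved this.

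\end{document}
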